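\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\D}{\mathbf D}
\newcommand{\PP}{\mathbf P}
\newcommand{\Jd}{\mathcal J_d}
\newcommand{\FF}{\mathcal F}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\pr}{pr}

\title[The Julia set of the Jouanolou foliations]{The Julia set of the Jouanolou foliations is transversally a Cantor set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every degree $d\ge2$ the Julia set of the Jouanolou foliation is transversally a Cantor set and has Lebesgue measure zero, which settles conjectures of Alvarez and Deroin. Every leaf accumulates on the whole Julia set, and on its complement the foliation is a fibration over a Hurwitz curve. In degrees $2$ and $3$, the base of this fibration gives local coordinates on the moduli space of foliations.
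\end{abstract}

\maketitle

\section{Introduction and statement of the main theorem}

Let $\mathbf F_d$ be the space of holomorphic foliations of degree $d\ge2$ on the complex projective plane $\PP^2$. The classical results on their dynamics, from Il'yashenko \cite{Il} to Loray and Rebelo \cite{LR}, produce large families with dense leaves. The Jouanolou foliation $\Jd$ \cite{Jo}, induced by the vector field
\[
V=y^d\frac{\partial}{\partial x}+z^d\frac{\partial}{\partial y}+x^d\frac{\partial}{\partial z}
\]
on $\C^3$, behaves quite differently. Alvarez and Deroin \cite{AD} proved that $\mathcal J_2$ is structurally stable and that its Fatou set is a disc bundle over the Klein quartic. They conjectured that its Julia set has measure zero and, on the strength of numerical experiments, that the Julia set of $\Jd$ is transversally a Cantor set for every $d$ (\cite[\S1 and \S13.2]{AD}; see also \cite{De}).

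In a recent preprint, Gehlawat \cite{Ge} proves that $\Jd$ is structurally stable for every $d$, and that the Fatou set of any nearby foliation is a disc bundle over a compact Riemann surface of genus $d(d+1)/2$. He also shows that the Julia set of $\Jd$ has no transversally isolated point, and leaves total disconnectedness and zero measure open. Corr\^ea and Reis \cite{CR} prove that every leaf accumulates on at least $\max\{1,3\lfloor (d+1)/2\rfloor-3\}$ of the $d^2+d+1$ singularities. This extends the computer-assisted exclusion of exceptional minimal sets for $d\le5$ by Camacho and de Figueiredo \cite{CF}. Deroin, Dupont and Kleptsyn \cite{DDK} bound the transverse dimension of the harmonic current by $(d-1)/(d+2)$, but this does not bound the size of its support.

We prove both conjectures on the Julia set, in all degrees.

\begin{thmA}
Let $d\ge2$ and let $J$ be the Julia set of $\Jd$.
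\begin{enumerate}
\item $J$ is transversally a Cantor set.
\item $J$ has Hausdorff dimension less than $4$, hence Lebesgue measure zero.
\item The closure of every leaf $F$ is $F\cup J$. In particular, every leaf accumulates on every singularity.
\item On $\PP^2\setminus J$, the leaves are the fibres of a holomorphic submersion onto the Hurwitz curve $x^{d+1}y+y^{d+1}z+z^{d+1}x=0$.
\end{enumerate}
Assertions (1)--(3) also hold for every foliation topologically conjugate to $\Jd$, with $J$ replaced by its image under the conjugacy.
\end{thmA}

Leaves are always taken in the regular part. The Julia set is that of Ghys, Gomez-Mont and Saludes \cite{GGS}, or that of Asuke \cite{As}; the two agree for $\Jd$ (\S\ref{ss:julia}). The proof uses neither a computer nor structural stability. Combined with structural stability, Theorem A gives an open subset of $\mathbf F_d$ whose members have a holomorphic first integral, with values in a compact curve, outside a closed set of measure zero.

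For $\FF$ near $\Jd$, let $B_\FF$ be the base of the Fatou fibration given by \cite{AD} for $d=2$ and by \cite{Ge} in general. We view it as a point of the Teichm\"uller space $\mathcal T_g$, where $g=d(d+1)/2$.

\begin{thmB}
The map $\FF\mapsto B_\FF$ is holomorphic, and the kernel of its differential at $\Jd$ is the tangent space to the $\mathrm{PGL}_3(\C)$-orbit. For $d=2$ and $d=3$, it sends any small slice transverse to this orbit biholomorphically onto an open subset of $\mathcal T_g$.
\end{thmB}

In particular, every curve close to the Klein quartic is the space of Fatou leaves of a foliation close to $\mathcal J_2$. Alvarez and Deroin conjecture more: that the whole stability component of $\mathcal J_2$ covers the moduli space of curves of genus $3$. Theorem B is only the local part of that conjecture, and we do not prove the global statement.

\section{Strategy for proving the main theorem}

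Put $N=d^2+d+1$. Let $L_x,L_y,L_z$ be the lines $x=0$, $y=0$, $z=0$ with the coordinate points removed. Their union $L$ is transverse to $\Jd$. The foliation has a symmetry group $\Gamma$ of order $3N$, and the quotient map $L\to L/\Gamma\simeq\C^*$ is
\begin{equation}\label{eq:v}
v=(-1)^d(z/y)^N\text{ on }L_x,\quad v=(-1)^d(x/z)^N\text{ on }L_y,\quad v=(-1)^d(y/x)^N\text{ on }L_z.
\end{equation}
We will see that every leaf in $J$ meets $L$, and never at a point where $v<0$. Introduce the strips
\[
\Sigma=\{|\im\lambda|<\pi\},\qquad \Sigma_d=\{|\im\lambda|<d\pi\}.
\]
Then $J$ is encoded by the set
\[
\Lambda=\{\mu\in\Sigma : v^{-1}(e^\mu)\subset J\}.
\]

\begin{proposition}\label{p:ifs}
There is an injective holomorphic map $\varphi:\Sigma_d\to\Sigma$, induced by holonomy, such that the maps
\[
g_j:\Sigma\to\Sigma,\qquad g_j(\lambda)=\varphi\bigl(\lambda+(2j-d-1)\pi i\bigr)\qquad(1\le j\le d)
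\]
satisfy $\Lambda=g_1(\Lambda)\sqcup\dots\sqcup g_d(\Lambda)$.
\end{proposition}

Assertions (1)--(3) of Theorem A follow from this by the Schwarz lemma and the Koebe distortion theorem (\S\ref{s:proof}).

To construct $\varphi$, we follow in each leaf the curves on which $-z^{d+1}/(x^dy)$ is real and positive. They solve a scalar differential equation which, like Loewner's, has one pole moving along the real axis. The monotonicity of two angles (\S\ref{s:wall}) shows that $\varphi$ is defined on all of $\Sigma_d$ and takes values in $\Sigma$.

It remains to prove that the part of $\Sigma$ missed by $\varphi$ does not meet $\Lambda$. A second holonomy map acts on this part as an automorphism (\S\ref{s:maps}). If it met $\Lambda$, we would obtain closed polygons of bounded size in Fatou leaves arbitrarily close to $J$. An index computation rules this out (\S\ref{s:polygons}).

The gradient argument of \S\ref{s:wandering} comes from \cite{AD}, and the choice of the $\ell^{d+1}$ norm from \cite{Ge}. The reduction of $V$ to a Lotka--Volterra system is classical; see \cite{MMNS}. The real Jouanolou field and iteration systems are also discussed in the notes \cite{ADn}.

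\section{Notation}

\begin{itemize}
\item $\Pi:\C^3\setminus\{0\}\to\PP^2$ is the projection, $R$ is the radial field, and $e_x,e_y,e_z$ are the coordinate points. We write $(x,y,z)=(x_1,x_2,x_3)$, with indices modulo $3$.
\item A \emph{trajectory} is a leaf of $V$ in $\C^3\setminus\{0\}$. A dot denotes the derivative in its complex time $t$.
\item $a=a_1=y^d/x$, $b=a_2=z^d/y$, $c=a_3=x^d/z$. Thus $\dot x_i=a_ix_i$ and
\begin{equation}\label{eq:LV}
\dot a_i=a_i(da_{i+1}-a_i).
\end{equation}
\item $G=\{\mathrm{diag}(1,\xi,\xi^{-d}):\xi^N=1\}$. This group acts freely outside the coordinate points. On $\{xyz\ne0\}$ the quotient map is $[a:b:c]$. As $N$ is odd, a point where $[a:b:c]$ is real lies in the $G$-orbit of a real point.
\item $\tau(x,y,z)=(y,z,x)$, and $\Gamma=\langle G,\tau\rangle$.
\item The singularities of $\Jd$ are the $N$ points where $a=b=c$. Their eigenvalues are proportional to $de^{\pm2\pi i/3}-1$. So they are hyperbolic, and their separatrices have nontrivial holonomy.
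\item The trajectory through $(0,0,1)$ is
\begin{equation}\label{eq:vertex}
x=t^{d+1}f_1(t^N),\qquad y=tf_2(t^N),\qquad z=f_3(t^N),
\end{equation}
where the $f_i$ are real power series with $f_1(0)=1/(d+1)$ and $f_2(0)=f_3(0)=1$. Applying $\tau$ gives the trajectories over $e_y$ and $e_x$.
\end{itemize}

\section{The wandering set and the Hurwitz curve}\label{s:wandering}

\subsection{Critical points along trajectories}
Put
\[
w_i=|x_i|^{d+1},\qquad \Phi=w_1+w_2+w_3,\qquad S=\sum_i|x_i|^{d-1}\bar x_i\,x_{i+1}^d .
\]
The derivative of $\Phi$ in the time direction $e\in\C$ is $(d+1)\re(Se)$, and $S=\sum w_ia_i$ when $xyz\ne0$. Let $\tilde B=\{S=0\}$ and $B=\Pi(\tilde B)$. The compact set $B$ contains no singularity and meets the coordinate lines exactly at $e_x,e_y,e_z$. The Hessian estimate in the next lemma is due to Gehlawat \cite[\S4]{Ge}; we give a short proof.

\begin{lemma}\label{l:min}
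On its trajectory, every point of $\tilde B$ is a strict local minimum of $\Phi$ and an isolated zero of index $1$ of the gradient of $\Phi$.
\end{lemma}

\begin{proof}
At $(0,0,1)$, formula \eqref{eq:vertex} gives $\Phi-1\sim|t|^{d+1}$ and $S\sim|t|^{d-1}\bar t$. This settles the case of the coordinate points.

Suppose $xyz\ne0$. Fix a time direction $e\neq0$ and write $ea_i=\xi_i+i\eta_i$. By \eqref{eq:LV}, the second derivative of $\Phi/(d+1)$ in this direction is
\[
d\sum w_i\xi_i(\xi_i+\xi_{i+1})-d\sum w_i\eta_i\eta_{i+1}+\sum w_i\eta_i^2 .
\]
Put $m_i=1/w_i$, $u_i=w_i\xi_i$ and $u_i'=w_i\eta_i$. Since $S=0$, we have $\sum u_i=\sum u_i'=0$, and the expression becomes
\[
-d\sum m_iu_iu_{i+1}-d\sum m_{i+1}u'_iu'_{i+1}+\sum w_i\eta_i^2 .
\]
On the plane $\sum u_i=0$ one has
\[
-(m\,u_1u_2+m'u_2u_3+m''u_3u_1)=m''u_1^2+(m'+m''-m)u_1u_2+m'u_2^2 .
\]
This form is positive definite exactly when $\sqrt m,\sqrt{m'},\sqrt{m''}$ satisfy the strict triangle inequalities.

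Now $\sum w_ia_i=0$ and $|w_ia_i|=|xyz|^d|x_{i+2}|^{-d}$. So the numbers $|x_i|^{-d}$ satisfy the weak triangle inequalities. The $\sqrt{m_i}$ are their powers of exponent $(d+1)/(2d)<1$, and therefore satisfy the strict ones. Hence the Hessian is positive definite.
\end{proof}

\subsection{Construction of the wandering set}
Let $D$ be the union of the leaves that meet $B$. From now on $J$ denotes $\PP^2\setminus D$; we check in \S\ref{ss:julia} that it is the Julia set.

\begin{proposition}\label{p:D}
The set $D$ is open. Every trajectory over $D$ is simply connected and projects bijectively onto its leaf. It contains exactly one point of $\tilde B$, at which $\Phi$ attains its minimum. The set $B$ is a compact Riemann surface, and the resulting projection $\pr:D\to B$ is a holomorphic submersion. On every trajectory over $J$, we have $\inf\Phi=0$.
\end{proposition}

\begin{proof}
We follow \cite[\S5]{AD}. The real flow $p'=-\|p\|^{1-3d}\,\bar S\,V$ is a descending gradient flow of $\Phi$ along trajectories. It is $C^1$ and commutes with scalars, so it is complete.

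Given $\beta\in\tilde B$, choose a closed disc around $\beta$ in its trajectory that contains no other zero of $S$, with $\Phi>\Phi(\beta)$ on its boundary. Thicken it to a flow box. On nearby plaques the gradient still has index $1$ along the boundary. By Lemma \ref{l:min}, each of them contains exactly one point of $\tilde B$, which varies continuously. Orbits starting near $\beta$ stay in their plaque and converge to that point.

Hence the set $A$ of points whose orbit converges to a point of $\tilde B$ is open. The limit is continuous on $A$ and locally constant along trajectories. The complement of $\Pi(A)$ is compact, invariant and disjoint from $B$. Over it, the derivative of $\log\Phi$ along the flow is negative and homogeneous of degree $0$. So $\Phi\to0$ along every orbit outside $A$.

Let $p$ lie in the closure of the basin of $\beta$ within the trajectory of $\beta$. Then $\Phi\ge\Phi(\beta)$ along the orbit of $p$. So $p\in A$, and $p$ belongs to the basin. The basin is thus the whole trajectory, which is therefore simply connected, and $D=\Pi(A)$. If $p$ and $\rho p$ both lie on this trajectory, the scalar $\rho$ preserves it, so $\rho\beta=\beta$ and $\rho=1$. Finally, $B$ is locally a continuous graph over a transversal. This gives it complex charts, in which $\pr$ is given by holonomy.
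\end{proof}

Three consequences will be used. The set $J$ is invariant under $\Gamma$ and under complex conjugation. It contains the separatrices, since leaves in $D$ have trivial holonomy. Lastly, the infimum of $\Phi$ on the trajectory of $p$ is upper semicontinuous in $p$, so it tends to $0$ when $p$ tends to a point over $J$.

\subsection{The base of the fibration}

\begin{proposition}\label{p:hurwitz}
$B$ is biholomorphic to the curve $x^{d+1}y+y^{d+1}z+z^{d+1}x=0$.
\end{proposition}

\begin{proof}
Fix the moduli $|x_i|>0$, up to a common factor. Modulo $G$, the equation $\sum w_ia_i=0$ has two solutions if the $|x_i|^{-d}$ satisfy the strict triangle inequalities, one in the case of equality, and none otherwise. So $B/G$ is the double of a triangle with vertices $e_x,e_y,e_z$, that is, a sphere. Thus $B$ is a cyclic cover of the sphere, totally ramified at three points.

At $e_x,e_y,e_z$ the transverse coordinates are $y/x,\ z/y,\ x/z$, on which $G$ acts by $\xi,\ \xi^{d^2},\ \xi^d$. The Hurwitz curve is smooth, and is the $G$-cover of the line $a+b+c=0$. Its local coordinates at the same points are $z/x,\ x/y,\ y/z$, with characters $\xi^{-d},\ \xi^{-1},\ \xi^{-d^2}$. Since $d^3\equiv1\pmod N$, the two triples correspond under $\xi\mapsto\xi^{-d}$. A cyclic cover of the sphere with three branch points is determined by these characters.
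\end{proof}

\section{The wall and its paths}\label{s:wall}

\subsection{A scalar equation}
Put
\[
s=-\frac bc=-\frac{z^{d+1}}{x^dy},\qquad q=\frac ac,\qquad \Delta=d+1+s-dq .
\]
By \eqref{eq:LV},
\begin{equation}\label{eq:sq}
\dot s=sc\Delta,\qquad \dot q=qc\,(1-ds-(d+1)q).
\end{equation}
The \emph{wall} is the set $\{xyz\ne0,\ s>0\}$. A \emph{pole} is a point of the wall where $\Delta=0$. At a pole $q=(d+1+s)/d>0$, and differentiating $c\Delta=(d+1)c-b-da$ gives
\begin{equation}\label{eq:second}
\ddot s=s\,c^2(d+1+s)(d+s+ds+q)\ne0 .
\end{equation}
A \emph{path} is a maximal curve contained in the wall and in a leaf, avoiding the poles. We parametrize it by $s$. Modulo $G$, paths are the maximal nonzero solutions of
\begin{equation}\label{eq:ode}
s\,\frac{dq}{ds}=\frac{q\,(1-ds-(d+1)q)}{d+1+s-dq}.
\end{equation}
By uniqueness, a solution is either real or nowhere real.

Along a leaf, $s$ vanishes to order $d+1$ on $L_z$, and $1/s$ vanishes to order $1$ on $L_y$ and to order $d$ on $L_x$. Moreover
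\[
\frac{(-q)^{d+1}}{s}=(-1)^d\Bigl(\frac yx\Bigr)^N,\qquad
\frac1{s^dq}=(-1)^d\Bigl(\frac xz\Bigr)^N,\qquad
-\frac{s^{d+1}}{q^d}=(-1)^d\Bigl(\frac zy\Bigr)^N .
\]
Take the appropriate root of $s$ as a coordinate on the plaques near $L$, and compare with \eqref{eq:v}. We find that the ends of paths on $L$ are, modulo $G$, exactly the following, with one of each type for every $\kappa\in\C^*$:
\[
\begin{array}{lllll}
(Z_\kappa)& q\sim\kappa s^{1/(d+1)}&\text{as }s\to0,&\text{ending on }L_z\text{ at}& v=(-\kappa)^{d+1};\\[2pt]
(Y_\kappa)& q\sim\kappa s^{-d}&\text{as }s\to\infty,&\text{ending on }L_y\text{ at}& v=1/\kappa;\\[2pt]
(X_\kappa)& q\sim\kappa s^{(d+1)/d}&\text{as }s\to\infty,&\text{ending on }L_x\text{ at}& v=-\kappa^{-d}.
\end{array}
\]
These solutions depend holomorphically on $\kappa$, and they are real exactly when $\kappa$ is real.

\subsection{Real arcs}
A \emph{real arc} is a maximal arc of a real trajectory in $\{xyz\neq0\}$ on which $s>0$ and $q>0$. Equivalently, the sign of $b$ is opposite to that of both $a$ and $c$. We orient it so that $|y|$ increases.

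\begin{lemma}\label{l:real}
A real arc starts on $L_y$, and ends on $L_x$, on $L_z$ or at $e_y$. If it ends on $L_x$, it lies in $D$. It contains at most one pole, and if it contains one, it ends on $L_x$.
\end{lemma}

\begin{proof}
Along the arc,
\[
|x|'=-|y|^d,\qquad |y|'=|z|^d,\qquad |z|'=-|x|^d .
\]
So in finite backward time we reach $y=0$ with $xz\ne0$, and in finite forward time we reach $xz=0$ with $y\ne0$. On the arc, $S$ is real and equals, up to a constant sign, $|yz|^d-|xy|^d-|xz|^d$. This is negative on $L_y$ and positive on $L_x$. Thus an arc ending on $L_x$ meets $B$.

By \eqref{eq:second}, every critical point of $s$ on the arc is a strict local minimum. So there is at most one, and $s$ increases after it. Since $s\to0$ on $L_z$ and, by \eqref{eq:vertex}, at $e_y$, such an arc ends on $L_x$.
\end{proof}

\begin{corollary}\label{c:real}
$D$ contains all the poles and all the points of $L$ where $v<0$. In particular, $\Lambda$ is a compact subset of $\Sigma$.
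\end{corollary}

\begin{proof}
Up to $G$, a pole lies on a real arc. Up to $\Gamma$, a point where $v<0$ is the end of a path $(X_\kappa)$ with $\kappa>0$, hence of a real arc ending on $L_x$. Compactness follows because $D$ is open and also contains the coordinate points.
\end{proof}

\subsection{The two ends of a path}

\begin{lemma}\label{l:ends}
\leavevmode
\begin{enumerate}
\item A path with $q<0$ is defined for all $s>0$. Its lower end is of type $Z$. Its upper end is of type $X$, of type $Y$, or is $e_z$.
\item A path with $\im q>0$ has a lower end $(Z_\kappa)$ with $\im\kappa>0$. Its upper end is of type $X$, of type $Y$, or is a pole.
\item In case (2), if the upper end is of type $X$ or is a pole, then $\arg\kappa>d\pi/(d+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show, by Painlev\'e's classical argument, that a path has a limit at each end $s_1\in[0,\infty]$ of its interval. Its accumulation set is compact and connected. It contains no singularity, since $s=-1$ at those points. Outside $e_x$ and $e_y$, the function $s$ is a holomorphic map to $\PP^1$. It is not identically $s_1$ on any plaque, by \eqref{eq:second} and because the coordinate lines are not invariant.

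Suppose that some accumulation point $p$ differs from $e_x$ and $e_y$. Choose an arbitrarily small flow box around $p$ such that $s\ne s_1$ on the boundaries of the plaques. The path is eventually trapped in one plaque, so it converges to $p$. If there is no such $p$, the path converges to $e_x$ or $e_y$. In all cases it converges within the plaque of its limit.

Next we use \eqref{eq:vertex}. On the plaque of $e_x$ we have $s\to-(d+1)$, so no path ends there. On the plaques of $e_y$ and $e_z$, both $s$ and $q$ are real Laurent series in $t^N$. The function $s$ has a simple zero in $t^N$ at $e_y$, and $1/s$ has one at $e_z$. So a path ending at one of these points is real. At $e_y$, moreover, $q\to1/(d+1)$.

If $0<s_1<\infty$, the limit is therefore in the wall. By maximality it is a pole, where $q>0$. This proves (1).

If $\im q>0$, both $1/\Delta$ and $1/(1-(d+1)q)$ have positive imaginary part. Equation \eqref{eq:ode} can be written
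\[
s\frac{d}{ds}\log q=\frac{d+1}{d}-\frac{N(1+s)}{d\,\Delta}.
\]
So $\arg q\in(0,\pi)$ is a decreasing function of $s$, and the lower end cannot be a pole. This proves (2).

For (3), consider
\[
\Theta=(d+1)\arg q-d\arg\bigl(1-(d+1)q\bigr),
\]
with the second argument in $(-\pi,0)$. By \eqref{eq:ode},
\[
\frac{s}{d+1}\,\frac{d}{ds}\log\frac{q^{d+1}}{(1-(d+1)q)^d}
=\frac{1-q}{\Delta}-\frac{ds\,(1-q)}{\Delta\,(1-(d+1)q)},
\]
and the right-hand side equals
\[
\frac1d-\frac{1+s}{d\,\Delta}-\frac{ds}{N+(d+1)s}\left(\frac{1+s}{\Delta}+\frac{d}{1-(d+1)q}\right).
\]
Its imaginary part is negative, so $\Theta$ is strictly decreasing. At the lower end, $\Theta\to(d+1)\arg\kappa$. At a pole, $\Theta\to d\pi$. At an end of type $X$ we have $q\to\infty$, so $\Theta\to d\pi+\lim\arg q\ge d\pi$. Hence $(d+1)\arg\kappa>d\pi$ in both cases.
\end{proof}

\section{Two holonomy maps}\label{s:maps}

\subsection{Definition of $\varphi$ and $\psi$}
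Put $\Sigma_d^+=\{0<\im\lambda<d\pi\}$ and $H=\{-\pi<\im\mu<0\}$.

For $\lambda\in\Sigma_d$, take the path $(X_\kappa)$ with $\kappa=-e^{-\lambda/d}$. By Lemma \ref{l:ends} and complex conjugation, its lower end is $(Z_{\kappa'})$ with $|\arg(-\kappa')|<\pi/(d+1)$. Define
\[
\varphi(\lambda)=(d+1)\Log(-\kappa')\in\Sigma .
\]
This path joins a point of $L_x$ where $v=(-1)^{d+1}e^\lambda$ to a point of $L_z$ where $v=e^{\varphi(\lambda)}$. The map $\varphi$ commutes with conjugation and sends $\Sigma_d^+$ into $H$.

For $\mu\in H$, take the path $(Y_\kappa)$ with $\kappa=e^{-\mu}$, and let $(Z_{\kappa'})$ be its lower end. Define
\[
\psi(\mu)=(d+1)\Log\kappa',\qquad\text{so that}\qquad 0<\im\psi(\mu)<(d+1)\pi .
\]
This path joins a point of $L_y$ where $v=e^\mu$ to a point of $L_z$ where $v=(-1)^{d+1}e^{\psi(\mu)}$.

Locally, both maps are holonomy maps written in logarithmic coordinates, so they are holomorphic. They are injective, because a solution of \eqref{eq:ode} is determined by its lower end.

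\begin{lemma}\label{l:inverse}
$\psi\circ\varphi=\mathrm{id}$ on $\Sigma_d^+$.
\end{lemma}

\begin{proof}
Let $\lambda_0$ be real, and let $\gamma$ be a real path defining $\varphi(\lambda_0)$. On $\gamma$, the sign of $c$ is opposite to that of $a$ and $b$. Since $(a,b,c)\circ\tau=(b,c,a)$, the curve $\tau\gamma$ is a real arc. It joins $L_y$ to $L_z$, so by Lemma \ref{l:real} it contains no pole.

Thus $\tau\gamma$ is a path, with ends $(Y_\kappa)$ and $(Z_{\kappa'})$, where $\kappa,\kappa'>0$. As $\tau$ preserves $v$, we get $\kappa=e^{-\varphi(\lambda_0)}$ and $(\kappa')^{d+1}=e^{\lambda_0}$. Holonomy along $\tau\gamma$ therefore extends $\psi$ to a neighbourhood of $\varphi(\lambda_0)$, with value $\lambda_0$ at that point. This holonomy is conjugate by $\tau$ to the inverse of the holonomy along $\gamma$. So $\psi\circ\varphi=\mathrm{id}$ near $\lambda_0$, and hence on $\Sigma_d^+$ by the identity theorem.
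\end{proof}

\subsection{The part missed by $\varphi$}
Put
\[
T=\{\mu\in H:\im\psi(\mu)>d\pi\},\qquad Q=\psi-(d+1)\pi i:\ T\to H .
\]
For $\mu\in T$, the path defining $\psi(\mu)$ ends at a point where $v=e^{Q(\mu)}$.

\begin{lemma}\label{l:T}
The set $T$ is the complement in $H$ of the closure of $\varphi(\Sigma_d^+)$. The boundary of $\varphi(\Sigma_d^+)$ in $H$ does not meet $\Lambda$. The map $Q$ is a biholomorphism of $T$ onto itself.
\end{lemma}

\begin{proof}
By Lemma \ref{l:inverse} and the injectivity of $\psi$, we have $\varphi(\Sigma_d^+)=\{\im\psi<d\pi\}$. Since $\psi$ is open, the boundary of this set in $H$ is $\{\im\psi=d\pi\}$. The corresponding paths end at points where $v<0$, so they lie in $D$. This proves the first two assertions.

For $\mu\in H$, consider the path $(Z_{\kappa'})$ with $\kappa'=-e^{\mu/(d+1)}$. By Lemma \ref{l:ends}, exactly one of the following holds:
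\begin{itemize}
\item its upper end is of type $X$, which means that $\mu\in\varphi(\Sigma_d^+)$;
\item its upper end is of type $Y$, which means that $\mu\in Q(T)$;
\item its upper end is a pole.
\end{itemize}
So the open set $Q(T)$ is disjoint from $\varphi(\Sigma_d^+)$, whence $Q(T)\subset T$. To obtain equality, it suffices to show that in the third case $\mu$ lies in the closure of $\varphi(\Sigma_d^+)$.

We may assume that the pole is a real point. By \eqref{eq:second}, the curve $\Delta=0$ is transverse to the foliation there, and $s$ is a coordinate on this curve. So there are local coordinates $(u,\sigma)$, real on real points, in which $\sigma$ is a first integral and $s=\sigma+u^2$. Our path is a branch of $u=\sqrt{s-\sigma_0}$ for $s<\sigma_0$.

Replace $\sigma_0$ by $\sigma_0\pm i\varepsilon$. The new path avoids the pole. It continues close to the half $u>0$ or the half $u<0$ of the real arc through the pole, according to the sign. By Lemma \ref{l:real}, one of these halves ends on $L_x$ and contains no further pole. For the corresponding sign, the new path has an upper end of type $X$, and its lower end tends to $(Z_{\kappa'})$ as $\varepsilon\to0$.
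\end{proof}

\begin{lemma}\label{l:K}
We have $\Lambda\cap\R\subset\varphi(\R)$. The set $K=\Lambda\cap T$ is compact, and $Q(K)=K$.
\end{lemma}

\begin{proof}
Let $\mu\in\Lambda\cap\R$. The path $(Z_{\kappa'})$ with $\kappa'=-e^{\mu/(d+1)}$ has $q<0$ and lies in $J$. Its upper end is not $e_z$. Nor is it of type $Y$, since $v$ would be negative there. So it is of type $X$, and $\mu\in\varphi(\R)$.

The open set $\varphi(\Sigma_d)$ is disjoint from $T$. Together with Lemma \ref{l:T}, this shows that $\Lambda$ does not meet $\partial T$. Hence $K$ is compact. It is invariant because paths lie in leaves.
\end{proof}

\section{Closed polygons in the leaves}\label{s:polygons}

\begin{proposition}\label{p:empty}
The set $K=\Lambda\cap T$ is empty.
\end{proposition}

\begin{proof}
Suppose not. Let $T_0$ be a component of $T$ that meets $K$, and let $\mu_0\in T_0$ be a boundary point of $K$.

Let $L_T=v^{-1}(e^T)$. Each $\zeta\in L_T\cap L_y$ is the end of a path of type $Y$. We call this path, oriented away from $\zeta$, the \emph{side} issuing from $\zeta$, and we denote its other end by $\hat Q(\zeta)$. Using $\tau$, we extend these definitions to all of $L_T$. Then $\hat Q$ is a $\Gamma$-equivariant bijection of $L_T$ that lifts $Q$.

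\begin{lemma}\label{l:periodic}
There is an integer $n\geq1$ such that $\hat Q^n$ is the identity on $v^{-1}(e^{T_0})$.
\end{lemma}

\begin{proof}
Take $\mu\in T_0\setminus K$ and $\zeta\in v^{-1}(e^\mu)$. The map $Q$ is an isometry of the Poincar\'e metric of $T$ and preserves $K$. So the orbit of $\mu$ stays at a constant distance from $K$, hence in a compact subset of $T\setminus K$.

The points $\hat Q^k(\zeta)$ thus lie in a single leaf and in a compact subset of $L\cap D$. Since $\pr$ is a local biholomorphism on $L\cap D$, they are finite in number. So $\hat Q^k(\zeta)=\zeta$ for some $k\ge1$. The leaf is simply connected, so the holonomy $\hat Q^k$ is the identity near $\zeta$. Therefore $Q^k=\mathrm{id}$ on $T_0$, and $n=3Nk$ works by equivariance.
\end{proof}

For $\mu\in T_0\setminus K$ and $\zeta\in v^{-1}(e^\mu)$, the successive sides issuing from $\zeta$ close up after at most $n$ steps. Stopping at the first return gives a polygon in a leaf of $D$. This polygon is simple. Indeed, distinct paths in the wall are disjoint, and the wall meets its images under $\tau^{\pm1}$ only where $[a:b:c]$ is real, whereas the sides are nowhere real. By Proposition \ref{p:D}, the polygon lifts to a simple closed curve in a simply connected trajectory.

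\begin{lemma}\label{l:index}
This curve surrounds the point of $\tilde B$ on its trajectory.
\end{lemma}

\begin{proof}
Let $e\in\C$ be the unit tangent to the curve in the time coordinate. Consider a side from $L_y$ to $L_z$, with lower end $(Z_{\kappa'})$; the other sides are images of such sides under $\tau^{\pm1}$. Along it $s$ decreases. By \eqref{eq:sq}, $-Se$ is a positive multiple of
\[
\frac{w_1q-w_2s+w_3}{\Delta}.
\]
The numerator has positive imaginary part and the denominator has negative imaginary part. So $-Se$ has a continuous argument $\vartheta\in(0,2\pi)$ on the open side.

At the start, $q\to0$, $w_2s\to0$, $w_3$ has a positive limit, and $\Delta/s\to1$. So $\vartheta\to0$. At the end, $w_2s$ and $w_3$ are $O(s)=o(|q|)$, and $\Delta\to d+1$. So $\vartheta\to\arg\kappa'\in(0,\pi)$.

The function $S$ is continuous and nonzero at the vertices, and the next side starts again with $\vartheta=0$. The tangent therefore turns by the angle $-\arg\kappa'$ at this vertex. Hence the total change of $\arg(Se)$ along the curve, corners included, is zero.

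By the theorem of turning tangents, the total change of $\arg e$ is $\pm2\pi$. So $S$ has winding number $\mp1$ along the curve, and it vanishes inside.
\end{proof}

Now let $\mu\to\mu_0$ in $T_0\setminus K$, and choose starting points in $\C^3$ that converge to a point over $v^{-1}(e^{\mu_0})$. The first $n$ lifted sides converge as well. So there are constants $\rho,\ell>0$ such that $\|p\|\ge\rho$ and $|t|\le\ell$ on all these curves, the time $t$ being counted from the starting point. The time is a single-valued holomorphic function on each of these trajectories. By the maximum principle, $|t|\le\ell$ inside the curves too.

Let $\beta$ be the enclosed point of $\tilde B$. Since $\mu_0\in\Lambda$, we have $\|\beta\|\to0$. By homogeneity there is a constant $c_0>0$ such that the solution starting at $\beta$ exists, with norm at most $2\|\beta\|$, on the disc of times of radius $c_0\|\beta\|^{1-d}$. Once $2\|\beta\|<\rho$, this solution does not meet the curve and so remains inside it. Thus $c_0\|\beta\|^{1-d}\le2\ell$. Since $d\ge2$, this contradicts $\|\beta\|\to0$.
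\end{proof}

\begin{proof}[Proof of Proposition \ref{p:ifs}]
Lemmas \ref{l:T} and \ref{l:K}, Proposition \ref{p:empty} and complex conjugation give $\Lambda\subset\varphi(\Sigma_d)$. For $\lambda'\in\Sigma_d$, we have $\varphi(\lambda')\in\Lambda$ if and only if the points where $v=(-1)^{d+1}e^{\lambda'}$ lie in $J$. By Corollary \ref{c:real}, this means that $\lambda'=\lambda+(2j-d-1)\pi i$ for some $\lambda\in\Lambda$ and some integer $j$. The condition $\lambda'\in\Sigma_d$ amounts to $1\le j\le d$. The images of the $g_j$ are disjoint because $\varphi$ is injective.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

\subsection{The Cantor set}\label{ss:cantor}
Every leaf meets every coordinate line. Indeed, a leaf cannot be bounded in the complementary affine chart, by Liouville's theorem. So it accumulates at a point of the line. This point is regular and the line is not invariant, so all nearby plaques meet the line.

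Consequently every leaf in $J$ meets $L$. Since $J$ contains the separatrices, $\Lambda$ is not empty.

The maps $g_j$ have disjoint images and $d\ge2$, so none of them is an automorphism of $\Sigma$. They therefore contract the Poincar\'e metric, uniformly on compact sets. Let $U$ be the open $r_0$-neighbourhood of $\Lambda$ for this metric, with $r_0>\operatorname{diam}\Lambda$. It is star-shaped about any point of $\Lambda$, hence simply connected, and $g_j(\overline U)\subset U$.

The $d^n$ images of $\overline U$ under compositions of $n$ of the $g_j$ are disjoint. By Proposition \ref{p:ifs}, they cover $\Lambda$ and each of them meets $\Lambda$. Their diameters tend to $0$. Hence $\Lambda$ is homeomorphic to $\{1,\dots,d\}^{\mathbf N}$. Near any of its regular points, $J$ is the product of a disc and a holonomy image of an open subset of $\Lambda$. This proves (1).

\subsection{The closures of the leaves}
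Call \emph{sectors} the $3N$ components of $L\setminus\{v<0\}$. The group $\Gamma$ permutes them simply transitively, and $\Log v$ identifies each of them with $\Sigma$. The paths defining the $g_j$, and their images under $\tau^{\pm1}$, give holonomy maps between sectors. We regard these maps as the edges of a $\Gamma$-invariant directed graph.

Fix a sector $\alpha$ of $L_z$. Lifting the family of paths parametrized by $\Sigma_d$, we see that the edges into $\alpha$ come from $d$ consecutive sectors $\gamma_1\alpha,\dots,\gamma_d\alpha$ of $L_x$. Here $\gamma_1\notin G$, and $\gamma_2\gamma_1^{-1}$ generates $G$. So the $\gamma_j$ generate the finite group $\Gamma$, and the graph is strongly connected. By \S\ref{ss:cantor}, the images of any point of $J\cap L$ under compositions of these maps are dense in $J\cap L$.

Let $F$ be a leaf. Its closure contains a regular point of $J$. This is clear if $F\subset J$. If $F\subset D$, it is closed in $D$ and not compact, so it accumulates on $J$. If it accumulates on a singularity, then it accumulates on a separatrix, because the singularity is hyperbolic.

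Being saturated, $\overline F$ contains a point of $J\cap L$, and hence all of $J\cap L$. So it contains every leaf in $J$, and the singularities as well. Since leaves in $D$ are closed in $D$, we obtain $\overline F=F\cup J$. This proves (3). Assertion (4) is given by Propositions \ref{p:D} and \ref{p:hurwitz}.

\subsection{The dimension}\label{ss:dim}
Uniformize the copy $U_\alpha$ of $U$ in each sector $\alpha$ by the unit disc $\D$. Each edge of the graph becomes a univalent map $\D\to\D$. All images lie in a disc $r\D$ with $r<1$, and edges with the same target have disjoint images. Fix $r<r'<1$. For a directed path $w$ of length $|w|$ in the graph, let $g_w$ be the corresponding composition.

By the Koebe theorem, the $g_w$ have uniformly bounded distortion on $r'\D$. So
\[
\operatorname{area}g_w(r\D)\le(1-\delta)\operatorname{area}g_w(r'\D)
\]
for a fixed $\delta>0$. The total area of the sets $g_w(r'\D)$ with $|w|=n$ is therefore $O((1-\delta)^n)$. By bounded distortion again,
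\begin{equation}\label{eq:area}
\sum_{|w|=n}\ \sup_{r'\D}|g_w'|^2=O\bigl((1-\delta)^n\bigr).
\end{equation}
Also $|g_w'(0)|\ge c_1^{|w|}$ for some $c_1>0$. Hence, for small $\varepsilon>0$,
\[
\sum_{|w|=n}\bigl(\operatorname{diam}g_w(r'\D)\bigr)^{2-\varepsilon}\longrightarrow0 .
\]
So $J\cap L$ has dimension at most $2-\varepsilon$, and $J$ has dimension at most $4-\varepsilon$. This proves (2).

Now let $h$ be a topological conjugacy from $\Jd$ to a foliation $\FF$. Assertions (1) and (3) are topological. The image of a sector is a topological transversal to $\FF$. It inherits a complex structure from $\FF$, for which the conjugated holonomy maps are holomorphic. Each $h(U_\alpha)$ is simply connected and relatively compact in this open Riemann surface, so it is biholomorphic to $\D$. The argument above applies unchanged and gives (2) for $h(J)$.

\subsection{Identification with the Julia set}\label{ss:julia}
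Both Julia sets, that of \cite{GGS} and that of \cite{As}, are closed and saturated and contain the separatrices. By (3), they contain $J$.

The converse is seen as in \cite[\S7]{AD}. Smooth vector fields on $B$ lift to holonomy-invariant transverse vector fields on $D$. These tend to zero at $J$, because along a trajectory the length of an invariant normal vector is proportional to $\|p\|^{-(d+2)}$ \cite[\S6.2]{AD}. So $D$ lies in the Fatou set of \cite{GGS}, which is contained in that of \cite{As}. This completes the proof of Theorem A. \qed

\section{Variation of the space of Fatou leaves}

We prove Theorem B. The argument is in the spirit of Ahlfors's finiteness theorem \cite{Ah} and of G\'omez-Mont's study of unfoldings \cite{GM}.

In \cite{AD} and \cite{Ge}, the base $B_\FF$ is realized as a smooth compact surface transverse to $\FF$, which meets each Fatou leaf once and depends continuously on $\FF$. Let $B_0$ be this surface for $\Jd$. Sliding along the leaves identifies $B_\FF$ with $B_0$, endowed with the complex structure induced by $\FF$. Local first integrals can be chosen holomorphic in $\FF$, so these structures form a holomorphic family. The map $\FF\mapsto B_\FF$ is clearly constant along the orbit of $\Jd$, near $\Jd$.

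Let $V'$ be a homogeneous vector field of degree $d$. Suppose that the family induced by $V+\varepsilon V'$ has zero Kodaira--Spencer class at $\varepsilon=0$. We must show that $V'$ is tangent to the orbit. Put $\Omega=\det(R,V,V')$.

\begin{lemma}\label{l:eta}
There is a holomorphic function $\eta$ on $\Pi^{-1}(D)$, homogeneous of degree $d+2$, such that $V\eta=\Omega$.
\end{lemma}

\begin{proof}
By assumption, near $B_0$ there are local first integrals $u(\cdot,\varepsilon)$ whose transition maps do not depend on $\varepsilon$ to first order. Choose local holomorphic vector fields $\Xi$, commuting with $R$, such that $\Xi u=-\partial_\varepsilon u$ at $\varepsilon=0$. They agree modulo $R$ and $V$. So $\eta=\det(R,V,\Xi)$ is well defined over a neighbourhood of $B_0$.

Differentiating $(V+\varepsilon V')u=0$ gives $V'u=[V,\Xi]u$. So $V'\equiv[V,\Xi]$ modulo $R$ and $V$. Since $\operatorname{div}V=0$ and $[V,R]=(1-d)V$, we get
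\[
V\eta=\det(R,V,[V,\Xi])=\Omega .
\]
We extend $\eta$ by integrating $\Omega\,dt$ along the trajectories over $D$, which are simply connected.
\end{proof}

\begin{lemma}\label{l:extend}
The function $\eta$ is a polynomial.
\end{lemma}

\begin{proof}
Let $p(\zeta)$ be a holomorphic lift to $\C^3$ of a transversal. The vector field
\[
\nu=\frac{\eta(p)}{\det(p,V(p),p')}\,\frac{\partial}{\partial\zeta}
\]
does not depend on the lift, and it is holomorphic outside $J$. The denominator does not change when $p(\zeta)$ slides along trajectories, since $V$ is homogeneous and divergence free. The numerator changes by $\int\Omega\,dt$. So for each map $g_w$ of \S\ref{ss:dim}, the difference $g_w^*\nu-\nu$ is holomorphic on the whole source disc.

Write $\nu_\alpha(\zeta)$ for the coefficient of $\nu$ on $U_\alpha\simeq\D$, and let $\gamma$ be the circle $|\zeta|=r'$. Consider the directed paths $w$ of length $n$ that end at $\alpha$, and let $\alpha(w)$ be the source of $w$. The curves $g_w(\gamma)$ bound disjoint discs covering $J\cap U_\alpha$. By Cauchy's theorem, for every $k\ge0$,
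\[
\int_\gamma\nu_\alpha\,\zeta^k\,d\zeta
=\sum_w\int_{g_w(\gamma)}\nu_\alpha\,\zeta^k\,d\zeta
=\sum_w\int_\gamma\nu_{\alpha(w)}\,g_w^k\,(g_w')^2\,d\zeta .
\]
By \eqref{eq:area}, the last sum tends to $0$ as $n\to\infty$. So all these moments vanish. As $J\cap U_\alpha$ does not disconnect the disc, $\nu_\alpha$ extends holomorphically across it.

Every leaf in $J$ meets some $U_\alpha$. Integrating $\Omega\,dt$ therefore extends $\eta$ near every point over the regular part. The local extensions agree because $D$ is dense. By Hartogs's theorem, $\eta$ is entire, and being homogeneous it is a polynomial.
\end{proof}

At a point over a singularity, $V=\rho R$ with $\rho\neq0$, and $\Omega=0$. So $\rho(d+2)\eta=V\eta=0$ there. The singularities are nondegenerate, so their ideal sheaf $\mathcal I$ fits into the Koszul sequence
\[
0\longrightarrow\mathcal O(1-d)\xrightarrow{\ V\ }T\PP^2\xrightarrow{\ \det(R,V,\cdot)\ }\mathcal I\otimes\mathcal O(d+2)\longrightarrow0 .
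\]
Since $H^1(\PP^2,\mathcal O(1-d))=0$, we have $\eta=\det(R,V,\Xi)$ for a linear vector field $\Xi$. Then $\det(R,V,V'-[V,\Xi])=0$. Thus $V'-[V,\Xi]$ is a constant multiple of $V$ modulo $R$, and $V'$ is tangent to the orbit.

Finally, the stabilizer of $\Jd$ is finite \cite{Jo}, so a slice has dimension $d^2+4d-6$. This equals $\dim\mathcal T_g=3(d^2+d-2)/2$ exactly when $d=2$ or $d=3$. Theorem B follows from the inverse function theorem. \qed

\end{document}
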